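\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem*{conjecture*}{Wiegold conjecture}

\newcommand{\Alt}{\mathsf{Alt}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\SAut}{\mathsf{SAut}}
\newcommand{\Adj}{\mathsf{Adj}}
\newcommand{\Op}{\mathsf{Op}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{On Wiegold's conjecture for the alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
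All generating $k$-tuples of the alternating or symmetric group of degree $n$ are Nielsen equivalent once $k\geq 150\sqrt{\log_2 n}$. The proof rests on an equidistribution theorem valid in every Nielsen class of every finite group.
\end{abstract}
\maketitle

\section{Introduction}

This paper establishes the following case of the conjectures of Wiegold and of Diaconis and Graham.

\begin{theorem*}
Let $G$ be $\Alt(n)$ or $\Sym(n)$, where $n\geq5$. If $k\geq150\sqrt{\log_2 n}$, then any two generating $k$-tuples of $G$ are Nielsen equivalent.
\end{theorem*}

Equivalently, for a given $k$ the conjectures hold in all degrees $5\leq n\leq 2^{(k/150)^2}$. They predict the same conclusion for all $n\geq 5$ and $k\geq3$, which we do not prove.

\subsection{$T_k$-systems and the Wiegold conjecture}

A generating $k$-tuple of a group $G$ is the same thing as an epimorphism from the free group $F_k$ onto $G$. Two tuples are \emph{Nielsen equivalent} if the epimorphisms differ by an element of $\Aut(F_k)$. The orbits of $\Aut(F_k)$ on the kernels of these epimorphisms are the \emph{$T_k$-systems} of $G$.

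\begin{conjecture*}
If $G$ is a nonabelian finite simple group and $k\geq3$, then all generating $k$-tuples of $G$ are Nielsen equivalent. In particular, $G$ has a single $T_k$-system.
\end{conjecture*}

The analogue for $\Sym(n)$ is due to Diaconis and Graham \cite{DG}. We refer to \cite{Lub,Pak} for surveys. Earlier results include the following.

\begin{theorem}
The Wiegold conjecture is true for $k$-tuples of $G$ when
\begin{itemize}
\item \cite{Gil,Eva} $G$ is $\PSL(2,p)$, $\PSL(2,2^m)$ or a Suzuki group, and $k\geq3$;
\item \cite{Gar} $G=\PSL(2,q)$ and $k\geq4$;
\item \cite{BPSV} $G$ is a small Ree group and $k\geq5$;
\item \cite{AG} $G$ is of Lie type and $k$ is large in terms of the rank of $G$;
\item \cite{Dav,Pak} $G=\Alt(n)$ with $6\leq n\leq10$, and $k=3$.
\end{itemize}
\end{theorem}

For alternating groups of arbitrary degree, the best bound on $k$ that we have found in the literature is linear in $n$. It comes from Whiston's theorem \cite{Whi} that an irredundant generating set of $\Alt(n)$ has at most $n-2$ elements.

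\subsection{Consequences}

For $n$ and $k$ as in the Main Theorem we obtain the following.
\begin{itemize}
\item The group $\Alt(n)$ has one $T_k$-system. In particular, it is not a quotient of $F_k$ by a characteristic subgroup.
\item The group $\Aut(F_k)$ induces the full alternating or symmetric group on the set of normal subgroups of $F_k$ with quotient $\Alt(n)$. Indeed, Gilman \cite{Gil} showed that for $k\geq4$ it does so on at least one orbit.
\end{itemize}

\subsection{The product replacement graph}

The vertices of the graph $\widetilde X_k(G)$ are the generating $k$-tuples of $G$, also called \emph{vectors}. Its edges are the \emph{Nielsen moves}: replacing an entry $g_i$ by $g_ig_j^{\pm1}$ or $g_j^{\pm1}g_i$ with $j\neq i$, inverting an entry, or swapping two entries. The connected components are the Nielsen classes, so the Main Theorem says that $\widetilde X_k(G)$ is connected. A vector is \emph{redundant} if a proper subtuple generates $G$.

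The product replacement algorithm \cite{CLMNO} runs a random walk on this graph and outputs one entry of the vector it reaches. Lubotzky and Pak \cite{LP} showed that property (T) for $\Aut(F_k)$ would make the walk mix rapidly \emph{inside each component}. Property (T) was later proved for $k\geq6$ by Kaluba, Kielak and Nowak \cite{KKN}, and related methods are applied to a variant of the algorithm in \cite{MM}. Here we use the inequality behind \cite{KKN} to show that there is only one component.

\subsection{A result for arbitrary finite groups}\label{sec:general}

Let $H$ be a subgroup of a finite group $G$, and write $y^u=uyu^{-1}$. An \emph{$H$-transvection} is a permutation of $G^m$ that replaces one entry $y_i$ by
\[
y_i\,(y_j^u)^{\pm1}\quad\text{or}\quad (y_j^u)^{\pm1}\,y_i,\qquad\text{where } j\neq i \text{ and } u\in H.
\]
An \emph{$H$-class} is an orbit in $G^m$ of the group generated by the $H$-transvections. The subgroup $\<y_i^u : 1\leq i\leq m,\ u\in H\>$ is the same for all members $y$ of an $H$-class $\cC$. We denote it by $N(\cC)$.

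\begin{theorem}\label{thm:bias}
Let $G$ be a finite group, $H\leq G$ and $m\geq7$. Let $y=(y_1,\ldots,y_m)$ be uniformly distributed on an $H$-class $\cC\subseteq G^m$. Let $\pi$ be a finite-dimensional unitary representation of $G$, and let $P$ be the orthogonal projection onto the vectors fixed by $N(\cC)$. Then, in operator norm,
\[
\big\|\,\E\,\pi(y_1)-P\,\big\|\leq 1000\,m\,2^{-m}.
\]
\end{theorem}

The bound does not depend on $G$, $H$, $\cC$ or $\pi$, and no connectivity is assumed. It is sharp up to the factor $1000m$: if $H=1$ and $\cC$ is the set of bases of $G=C_2^m$, then each nontrivial character has mean $-1/(2^m-1)$.

\subsection{Proof outline}

As in \cite{Eva,Gar,BPSV}, the goal is to connect a given vector to a redundant one. Those papers work through a list of maximal subgroups. We instead fix the entries one at a time and follow the orbits of the subgroup $H$ generated by the entries fixed so far. The remaining entries may be moved anywhere in their $H$-class, so Theorem~\ref{thm:bias} supplies a random choice $y$ for the next entry.

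The random subproducts of Babai, Cooperman, Finkelstein, Luks and Seress \cite{BCFLS} are a classical way to reduce the number of orbits by a constant factor with each new generator. An argument of that kind needs about $\log_2 n$ entries. No argument that uses only transitivity can do better, as the regular action of $C_2^k$ shows. We therefore apply Theorem~\ref{thm:bias} to the action on \emph{pairs}. It shows that the orbits of $H$ and of $yHy^{-1}$ hardly overlap, so that one new entry multiplies the size of a typical orbit by $2^\ell$, where $\ell$ is proportional to $k$. In this way $k$ entries suffice for degrees exponential in $k^2$. This is carried out in Section~\ref{sec:intransitive}, and the proof is completed in Section~\ref{sec:redundant}.

Theorem~\ref{thm:bias} is proved in Section~\ref{sec:bias}. Random subproducts show that the space of vectors fixed by the $H$-conjugates of $m-1$ entries changes very little under a single $H$-transvection. A Poincar\'e inequality, uniform in $H$, turns this local statement into a global one. We derive that inequality in Section~\ref{sec:classes} by averaging the inequality of \cite{KKN} over conjugations by $H$. Transferring sum-of-squares inequalities by averaging is the method of \cite{KKN} itself; see also \cite{KK}.

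Two substantial results are quoted. One is the computer-certified inequality of \cite{KKN}, stated in Appendix~\ref{app}. The other is the classification of $6$-transitive groups.

\medskip
{\bf Convention.} Logarithms are to base $2$. We have not tried to optimise the constants.

\section{Relative Nielsen classes}\label{sec:classes}

\subsection{General notation}

We write $[m]=\{1,\ldots,m\}$. For self-adjoint operators, $A\leq B$ means that $B-A$ is positive semidefinite. In Sections~\ref{sec:classes} and~\ref{sec:bias} we fix a finite group $G$, a subgroup $H$, an integer $m\geq7$ and an $H$-class $\cC\subseteq G^m$. The tuple $y$ is uniformly distributed on $\cC$. For $I\subseteq[m]$ we put
\[
N_I(y)=\<y_i^u : i\in I,\ u\in H\>,
\]
so that $N_{[m]}(y)=N(\cC)$.

\subsection{Generalities}

\begin{lem}\label{lem:symmetry}
The following hold.
\begin{enumerate}
\item[(i)] The distribution of $N_I(y)$ depends only on $|I|$.
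\item[(ii)] Let $w$ be a word in $x_1^{\pm1},\ldots,x_m^{\pm1}$ that contains, for some $i$, exactly one occurrence of $x_i^{\pm1}$. Then $w(y)$ has the same distribution as $y_1$.
\item[(iii)] Given $y_1,\ldots,y_{m-1}$, the conditional distribution of $y_m$ is invariant under left and right multiplication by $N_{[m-1]}(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Every product of $H$-transvections permutes $\cC$ and so preserves the distribution of $y$. Three transvections give
\[
(y_i,y_j)\to(y_iy_j,y_j)\to(y_iy_j,y_i^{-1})\to(y_j,y_i^{-1}).
\]
This proves (i), and shows that all the elements $y_i^{\pm1}$ have the same distribution.

For (ii), we may replace $w$ by its inverse and assume that $w=ax_ib$, where $a$ and $b$ do not involve $x_i$. Replacing $y_i$ by $w(y)$ is then a product of transvections.

For (iii), note that the set of last entries that complete $(y_1,\ldots,y_{m-1})$ to a member of $\cC$ is closed under left and right multiplication by every $y_i^u$ with $i<m$.
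\end{proof}

\subsection{A Poincar\'e inequality}

A \emph{random $H$-transvection} $s$ is obtained by choosing the ordered pair $(i,j)$, the element $u\in H$ and one of the four forms in Section~\ref{sec:general}. These choices are uniform, and independent of each other and of $y$.

\begin{prop}\label{prop:poincare}
For every map $\Phi$ from $\cC$ to a finite-dimensional Hilbert space,
\[
\E\,\|\Phi(y)-\E\,\Phi(y)\|^2\leq 53\,m\ \E\,\|\Phi(sy)-\Phi(y)\|^2 .
\]
\end{prop}

\begin{proof}
Taking coordinates, we may assume that $\Phi$ is complex-valued. For a permutation $s$ of $G^m$, let $U_s$ be the unitary operator $\Phi\mapsto\Phi\circ s$ on $\ell^2(G^m)$. For each two-element subset $e=\{i,j\}$ of $[m]$, let $S_e$ be the list of the eight transvections that involve the indices $i,j$ and have $u=1$. Put $D_e=\sum_{s\in S_e}(1-U_s)$. The group $\SAut(F_m)$ acts on $G^m=\mathrm{Hom}(F_m,G)$ by precomposition, so Proposition~\ref{prop:KKN} gives
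\begin{equation}\label{eq:KKN}
\sum_{e\neq e'}D_eD_{e'}\geq\kappa\sum_eD_e,\qquad \kappa=0.046\,(m-2).
\end{equation}

For $\mathbf u=(u_1,\ldots,u_m)\in H^m$, let $\gamma$ be the permutation of $G^m$ sending $(y_1,\ldots,y_m)$ to $(y_1^{u_1},\ldots,y_m^{u_m})$. Put
\[
D_e(\mathbf u)=\sum_{s\in S_e}\big(1-U_{\gamma^{-1}s\gamma}\big).
\]
These operators are obtained from the $D_e$ by conjugating with a single unitary, so they also satisfy \eqref{eq:KKN}. If $s$ replaces $y_i$ by $y_iy_j$, then $\gamma^{-1}s\gamma$ replaces $y_i$ by $y_iy_j^{v}$, where $v=u_i^{-1}u_j$. The other forms behave in the same way. Hence, for $e=\{i,j\}$ with $i<j$, the operator $D_e(\mathbf u)$ depends only on $v_e=u_i^{-1}u_j$.

Now choose $\mathbf u$ uniformly from $H^m$ and let $\overline D_e=\E\,D_e(\mathbf u)$. If $e\neq e'$, then $e'$ contains an index outside $e$, so $v_e$ and $v_{e'}$ are independent and uniform on $H$. Therefore
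\[
\E\,[D_e(\mathbf u)D_{e'}(\mathbf u)]=\overline D_e\,\overline D_{e'}.
\]
Put $\overline D=\sum_e\overline D_e$. Each $\overline D_e$ is self-adjoint, so averaging \eqref{eq:KKN} over $\mathbf u$ yields
\[
\overline D^{\,2}=\sum_e\overline D_e^{\,2}+\sum_{e\neq e'}\overline D_e\,\overline D_{e'}\geq\kappa\,\overline D .
\]
Thus every positive eigenvalue of $\overline D$ is at least $\kappa$.

Finally, $\overline D=4m(m-1)(1-\E\,U_s)$, where $s$ is a random $H$-transvection. It preserves $\ell^2(\cC)$, and for the inner product given by the uniform distribution on $\cC$ we have
\[
\<\overline D\Phi,\Phi\>=2m(m-1)\ \E\,|\Phi(sy)-\Phi(y)|^2 .
\]
As $\cC$ is a single orbit, the kernel of $\overline D$ on $\ell^2(\cC)$ consists of the constants. The proposition follows, because $2m(m-1)/\kappa\leq53m$ for $m\geq7$.
\end{proof}

\subsection{A lemma on partitions}

Let $\cP$ be a partition of a finite set $X$, and let $\cP(x)$ be the part containing $x$. Write $\E_x$ for the average over $x\in X$, and put
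\[
\sigma(\cP)=\E_x\log|\cP(x)|.
\]
The next lemma is a form of the submodularity of entropy.

\begin{lem}\label{lem:partitions}
Let $\cP$ and $\cQ$ be refinements of a partition $\cR$, and suppose that $\sigma(\cP)=\sigma(\cQ)$. Then
\[
\sigma(\cR)\geq\sigma(\cP)-\log\E_x\frac{|\cP(x)\cap\cQ(x)|}{\sqrt{|\cP(x)|\,|\cQ(x)|}} .
\]
\end{lem}

\begin{proof}
Put $\tau=\E_x\log|\cP(x)\cap\cQ(x)|$. Grouping the points $x$ according to the pair $(\cP(x),\cQ(x))$ gives
\[
\sum_{x\in X}\frac{|\cP(x)|\,|\cQ(x)|}{|\cR(x)|\,|\cP(x)\cap\cQ(x)|}
\leq\sum_{R\in\cR}\frac1{|R|}\sum_{\substack{A\in\cP,\ B\in\cQ\\ A,B\subseteq R}}|A|\,|B|=|X|.
\]
By Jensen's inequality, $2\sigma(\cP)-\sigma(\cR)-\tau\leq0$. By Jensen's inequality again, the logarithm in the statement is at least $\tau-\sigma(\cP)$. Combining the two bounds proves the lemma.
\end{proof}

\section{Eliminating the bias of an entry}\label{sec:bias}

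In this section we prove Theorem~\ref{thm:bias}. Let $\pi$ be a unitary representation of $G$ on a finite-dimensional space $V$. Let $P_I=P_I(y)$ be the orthogonal projection onto the vectors fixed by $N_I(y)$. We put
\[
T=\E\,\pi(y_1),\qquad M_j=\E\,P_{[j]}\quad(1\leq j\leq m).
\]
By Lemma~\ref{lem:symmetry}, the operator $T$ is self-adjoint and $\E\,P_I=M_{|I|}$ for every nonempty $I$. Clearly $T\leq1$ and $0\leq M_j\leq1$.

The first lemma shows that the operators $M_j$ approach $T$ exponentially fast.

\begin{lem}\label{lem:sandwich}
We have
\begin{align}
T&\leq M_j &&\text{for }1\leq j\leq m-1,\label{eq:lower}\\
M_j&\leq T+2^{-j}(1-T) &&\text{for }1\leq j\leq m.\label{eq:upper}
\end{align}
\end{lem}

\begin{proof}
Let $j\leq m-1$. By parts (ii) and (iii) of Lemma~\ref{lem:symmetry},
\[
T=\E\,\pi(y_m)=\E\,[P_{[j]}\,\pi(y_m)\,P_{[j]}].
\]
Hence $\<Tf,f\>\leq\E\,\|P_{[j]}f\|^2=\<M_jf,f\>$ for all $f\in V$. This is \eqref{eq:lower}.

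Now let $j\leq m$. For $a\in\{0,1\}^j$ put $c_a=y_1^{a_1}\cdots y_j^{a_j}$, where the exponents denote powers, and let
\[
C=2^{-j}\sum_a\pi(c_a).
\]
Every $c_a$ lies in $N_{[j]}(y)$, so $P_{[j]}C=P_{[j]}$. Therefore $P_{[j]}=C^*P_{[j]}C\leq C^*C$. If $a_i\neq b_i$, then the $i$th letter occurs exactly once in the word $c_a^{-1}c_b$. By Lemma~\ref{lem:symmetry}(ii), we thus have $\E\,\pi(c_a^{-1}c_b)=T$ whenever $a\neq b$. It follows that
\[
M_j\leq\E\,C^*C=2^{-j}+(1-2^{-j})\,T,
\]
which is \eqref{eq:upper}.
\end{proof}

The second lemma shows that $M_{m-1}$ is almost a projection.

\begin{lem}\label{lem:projection}
Every eigenvalue of $M=M_{m-1}$ other than $1$ is at most $1000\,m\,2^{-m}$.
\end{lem}

\begin{proof}
Fix $f\in V$ and define $\Phi(y)=P_{[m-1]}(y)f$. Then $\E\,\Phi(y)=Mf$ and $\E\,\|\Phi(y)\|^2=\<Mf,f\>$, so
\begin{equation}\label{eq:variance}
\E\,\|\Phi(y)-\E\,\Phi(y)\|^2=\<(M-M^2)f,f\>.
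\end{equation}

Let $s$ be a fixed $H$-transvection, and let $i$ be the index of the entry that it changes. If $i=m$, then $\Phi(sy)=\Phi(y)$. Otherwise put $I=[m-1]\setminus\{i\}$, so that $P_I(sy)=P_I(y)$. The range of $P_{[m-1]}$ is contained in that of $P_I$. Hence, by Lemma~\ref{lem:sandwich},
\[
\E\,\|P_I(y)f-\Phi(y)\|^2=\<(M_{m-2}-M_{m-1})f,f\>\leq2^{2-m}\<(1-T)f,f\>.
\]
The same bound holds with $sy$ in place of $y$, since $sy$ is also uniform on $\cC$. In both cases we obtain
\[
\E\,\|\Phi(sy)-\Phi(y)\|^2\leq2^{4-m}\<(1-T)f,f\>.
\]
As $f$ is arbitrary, Proposition~\ref{prop:poincare} and \eqref{eq:variance} give
\[
M-M^2\leq848\,m\,2^{-m}(1-T).
\]
By \eqref{eq:upper} we have $1-M\geq(1-2^{1-m})(1-T)\geq\frac{63}{64}(1-T)$. Consequently
\[
M(1-M)\leq1000\,m\,2^{-m}(1-M),
\]
and the lemma follows by evaluating on an eigenvector.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
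Put $N=N(\cC)$. The operators $T$ and $M$ are averages of operators $\pi(g)$ with $g\in N$. They therefore act as the identity on the space $V^N$ of fixed vectors and preserve its orthogonal complement $W$.

Suppose that $Mf=f$. Then $\E\,\|P_If\|^2=\|f\|^2$ for every $I$ of size $m-1$. So $f$ is fixed by all the corresponding subgroups $N_I(y)$, and these generate $N$. Thus $1$ is not an eigenvalue of $M$ on $W$. By \eqref{eq:lower} and Lemma~\ref{lem:projection}, we have $T\leq1000\,m\,2^{-m}$ on $W$. On the other hand, \eqref{eq:upper} with $j=m$ gives $T\geq-1/(2^m-1)$. This proves the theorem.
\end{proof}

\section{Eliminating the intransitive subgroups}\label{sec:intransitive}

From now on $G$ is $\Alt(n)$ or $\Sym(n)$. In this section $n\geq9$, and we put
\[
\ell=\big\lceil\sqrt{\log n}\,\big\rceil+2,\qquad \eps=2^{-\ell}.
\]
Then $\ell\geq4$ and $\log n\leq(\ell-2)^2$. Since $5000\,\ell\leq16^\ell$, we also have
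\begin{equation}\label{eq:eps}
1000\,m\,2^{-m}\leq\eps\qquad\text{for all }m\geq5\ell.
\end{equation}

Fix a connected component of $\widetilde X_k(G)$. We call a subgroup \emph{$j$-reachable} if it equals $\<g_1,\ldots,g_j\>$ for some vector $(g_1,\ldots,g_k)$ in this component. The trivial subgroup is $0$-reachable. Given a $j$-reachable subgroup $H$, a \emph{successor} of $H$ is a $(j+1)$-reachable subgroup of the form $\<H,g\>$.

\begin{lem}\label{lem:next}
Let $H\neq G$ be $j$-reachable, where $j\leq k-5\ell$. Then there is a random element $g$ of $G$ with the following properties.
\begin{enumerate}
\item[(i)] The subgroup $\<H,g\>$ is always a successor of $H$.
\item[(ii)] For every finite $G$-set $Z$ and every real function $f$ on $Z$,
\[
\E\,\<gf,f\>\leq\eps\|f\|^2+(1-\eps)\|Pf\|^2,
\]
where $P$ is the orthogonal projection onto the $\Alt(n)$-invariant functions.
\end{enumerate}
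\end{lem}

\begin{proof}
Choose a vector $(g_1,\ldots,g_k)$ in the component with $H=\<g_1,\ldots,g_j\>$. Let $\cC$ be the $H$-class of $(g_{j+1},\ldots,g_k)$, and let $g$ be the first entry of a uniformly random member of $\cC$. An $H$-transvection of the last $k-j$ entries is a product of Nielsen moves that leave $g_1,\ldots,g_j$ unchanged. This gives (i).

The subgroup $N=N(\cC)$ is normalised by $H$ and contains $g_{j+1},\ldots,g_k$, so it is normal in $G$. It is nontrivial because $H\neq G$. Hence $N$ contains $\Alt(n)$. Let $P_N$ be the projection onto the $N$-invariant functions. Theorem~\ref{thm:bias} and \eqref{eq:eps} give
\[
\E\,\<gf,f\>\leq\|P_Nf\|^2+\eps\|f-P_Nf\|^2=\eps\|f\|^2+(1-\eps)\|P_Nf\|^2 .
\]
As $\|P_Nf\|\leq\|Pf\|$, this gives (ii).
\end{proof}

We now fix $t\in\{1,\ldots,6\}$. Let $X$ be the set of $t$-tuples of distinct points of $[n]$. A \emph{fibre} is the set of members of $X$ with given first $t-1$ entries, so each fibre has $d=n-t+1$ elements. Since $n\geq9$, the group $\Alt(n)$ is $(t+1)$-transitive. It is therefore transitive on $X$, and also on the ordered pairs of distinct elements of a common fibre.

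Let $H$ be a $(t-1)$-transitive subgroup of $G$; for $t=1$ this is no condition. Let $\cP_H$ be the partition of $X$ into the intersections of the $H$-orbits with the fibres. As $H$ permutes the fibres transitively,
\begin{equation}\label{eq:density}
\frac{|\cP_H(x)|}{d}=\frac{|Hx|}{|X|}\qquad\text{for all }x\in X.
\end{equation}
We measure progress by three quantities:
\begin{itemize}
\item $o(H)$, the number of orbits of $H$ on $X$;
\item $\sigma(H)=\sigma(\cP_H)$, which lies between $0$ and $\log n$;
\item $\mu(H)=\max_x|Hx|/|X|$, the density of a largest orbit.
\end{itemize}
By \eqref{eq:density}, every orbit has density at least $1/d$, so $o(H)\leq d$. Moreover,
\begin{equation}\label{eq:orbits}
\E_x\frac1{|\cP_H(x)|}=\frac{o(H)}d .
\end{equation}

In the next three lemmas, $H$ is $j$-reachable with $j\leq k-5\ell$, and is $(t-1)$-transitive but not $t$-transitive. In particular $H\neq G$. We let $g$ be the random element of Lemma~\ref{lem:next}. Inner products of functions are sums of products divided by $|X|$.

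\subsection{$H$ has many orbits}

\begin{lem}\label{lem:many}
Some successor $H'$ of $H$ satisfies $o(H')-1\leq\frac23\,(o(H)-1)$.
\end{lem}

\begin{proof}
Let $f_1,\ldots,f_{o(H)}$ be an orthonormal basis of the $H$-invariant real functions on $X$, with $f_1$ constant. The operator $Q=\frac14(2+g+g^{-1})$ is positive semidefinite. It is the identity on the $\<H,g\>$-invariant functions, which form a subspace of the span of the $f_i$. Hence
\[
o(\<H,g\>)\leq\sum_i\<Qf_i,f_i\>=1+\sum_{i\geq2}\frac{1+\<gf_i,f_i\>}2 .
\]
For $i\geq2$ we have $Pf_i=0$, so $\E\,\<gf_i,f_i\>\leq\eps$. Since $(1+\eps)/2\leq2/3$, some value of $g$ is as required.
\end{proof}

\subsection{$H$ has only small orbits}

This is the step in which one entry gains a factor of order $2^\ell$.

\begin{lem}\label{lem:small}
Some successor $H'$ of $H$ satisfies
\[
\sigma(H')\geq\sigma(H)-\log\Big(\eps+\frac{o(H)}d+\mu(H)\Big).
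\]
\end{lem}

\begin{proof}
Let $Z$ be the set of pairs $(x,x')$ of elements of $X$ that lie in a common fibre, with $x=x'$ allowed. Write $\cP=\cP_H$ and $e(x)=|\cP(x)|$. Define a function on $Z$ by
\[
f(x,x')=\begin{cases}e(x)^{-1/2}&\text{if }x'\in\cP(x),\\0&\text{otherwise.}\end{cases}
\]
Then $\|f\|=1$. The group $\Alt(n)$ has two orbits on $Z$, namely the diagonal and its complement. Their sizes are $|X|$ and $(d-1)|X|$. Using the Cauchy--Schwarz inequality, \eqref{eq:density} and \eqref{eq:orbits}, we find
\begin{align*}
\|Pf\|^2&=\Big(\E_x\frac1{\sqrt{e(x)}}\Big)^2+\frac1{d-1}\Big(\E_x\frac{e(x)-1}{\sqrt{e(x)}}\Big)^2\\
&\leq\E_x\frac1{e(x)}+\E_x\frac{e(x)-1}{d-1}\ \leq\ \frac{o(H)}d+\mu(H).
\end{align*}
By Lemma~\ref{lem:next}, we can therefore fix a value of $g$ with
\[
\<gf,f\>\leq\eps+\frac{o(H)}d+\mu(H).
\]

Put $H'=\<H,g\>$ and $\cQ=g\cP$. As $g$ permutes the fibres, $\cQ=\cP_{gHg^{-1}}$. So $\cP$ and $\cQ$ both refine $\cP_{H'}$, and $\sigma(\cQ)=\sigma(\cP)$. Directly from the definition of $f$,
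\[
\<gf,f\>=\E_x\frac{|\cP(x)\cap\cQ(x)|}{\sqrt{|\cP(x)|\,|\cQ(x)|}} .
\]
Lemma~\ref{lem:partitions} now gives $\sigma(H')\geq\sigma(H)-\log\<gf,f\>$.
\end{proof}

\subsection{$H$ has a large orbit}

Put $\omega(H)=(1-\mu(H))/\mu(H)$. This vanishes if $H$ is transitive on $X$, and is at least $1/n$ otherwise.

\begin{lem}\label{lem:large}
Some successor $H'$ of $H$ satisfies
\[
\omega(H')\leq\omega(H)\cdot\min\big\{\tfrac23,\ \omega(H)+\eps\big\}.
\]
\end{lem}

\begin{proof}
Let $O$ be a largest orbit of $H$, and put $Y=X\setminus O$. Write $\mu=\mu(H)$, $\delta=1-\mu$ and $a=(1-\eps)\delta$. The indicator function $f$ of $Y$ has $\|f\|^2=\delta$ and $\|Pf\|^2=\delta^2$. By Lemma~\ref{lem:next}, we can fix a value of $g$ with
\[
\frac{|Y\cap gY|}{|X|}\leq\eps\delta+(1-\eps)\delta^2=\delta(a+\eps).
\]
The set $O\cup gO$ lies in a single orbit of $H'=\<H,g\>$. Hence
\[
1-\mu(H')\leq\delta(a+\eps)\qquad\text{and}\qquad\mu(H')\geq1-\delta(a+\eps)=\mu(1+a).
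\]
It follows that $\omega(H')\leq\omega(H)\,(a+\eps)/(1+a)$. Since $a\leq1-\eps$, the factor $(a+\eps)/(1+a)$ is at most $1/(2-\eps)\leq2/3$. It is also at most $a+\eps\leq\omega(H)+\eps$.
\end{proof}

\section{Connecting to a redundant vector}\label{sec:redundant}

We first combine the three lemmas, keeping the notation of Section~\ref{sec:intransitive}.

\begin{prop}\label{prop:step}
Let $1\leq t\leq6$. Suppose that some $(t-1)$-transitive subgroup is $j$-reachable, where $j\leq k-13\ell$. Then some $t$-transitive subgroup is $j'$-reachable with $j'\leq j+8\ell$.
\end{prop}

\begin{proof}
Starting from the given subgroup, we pass repeatedly to a successor, and stop as soon as the current subgroup $H$ is transitive on $X$. We shall take at most $8\ell$ steps. As $j+8\ell\leq k-5\ell$, the three lemmas apply at every step.

\smallskip
\noindent\textbf{Step 1.} Apply Lemma~\ref{lem:many} a total of $2\ell$ times. Since $(2/3)^2<1/2$, we then have $o(H)-1\leq\eps d$. If we have not stopped, then $o(H)\geq2$, and so $o(H)/d\leq2\eps$. This inequality persists when $H$ is enlarged.

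\smallskip
\noindent\textbf{Step 2.} Apply Lemma~\ref{lem:small} as long as $\mu(H)<\eps$. Each application increases $\sigma(H)$ by at least $-\log(4\eps)=\ell-2$. Since $0\leq\sigma(H)\leq\log n\leq(\ell-2)^2$, there are at most $\ell-2$ applications. Afterwards $\mu(H)\geq\eps$, and hence $\omega(H)\leq2^\ell$.

\smallskip
\noindent\textbf{Step 3.} Apply Lemma~\ref{lem:large}. After $4\ell$ applications we have $\omega(H)\leq(2/3)^{4\ell}\,2^\ell\leq\eps$. Each further application multiplies $\omega(H)$ by at most $2\eps=2^{1-\ell}$. After $\ell-2$ more of them,
\[
\omega(H)\leq2^{-\ell-(\ell-1)(\ell-2)}<2^{-(\ell-2)^2}\leq\frac1n ,
\]
so $H$ is transitive on $X$.

\smallskip
The total number of steps is at most $2\ell+(\ell-2)+4\ell+(\ell-2)\leq8\ell$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Fix a connected component of $\widetilde X_k(G)$. We claim that it contains a vector whose first $k-2$ entries generate $G$.

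If $n\leq8$, then $|G|<2^{16}$, so at most $15$ entries of any vector already generate $G$. The claim follows by permuting the entries.

Suppose that $n\geq9$. Then $\sqrt{\log n}>1.78$, and so
\[
53\ell\leq53\sqrt{\log n}+159\leq150\sqrt{\log n}\leq k .
\]
We start from the trivial subgroup and apply Proposition~\ref{prop:step} for $t=1,\ldots,6$ in turn. This is allowed because $40\ell\leq k-13\ell$. We obtain a vector $(g_1,\ldots,g_k)$ in the component and an index $j\leq48\ell$ such that $H=\<g_1,\ldots,g_j\>$ is $6$-transitive. By the classification of finite simple groups, a $6$-transitive subgroup of $\Sym(n)$ contains $\Alt(n)$; see \cite{Cam}. If $H\neq G$, then one of the later entries is an odd permutation, and we swap it into position $j+1$. As $j+1\leq k-2$, the claim is proved.

Now fix a generating pair $(a,b)$ of $G$, and take a vector as in the claim. Multiplying its last two entries by suitable words in the first $k-2$, we turn them into $a$ and $b$. Multiplying each of the first $k-2$ entries by a suitable word in $a$ and $b$, we then turn it into the identity. Thus every component of $\widetilde X_k(G)$ contains $(1,\ldots,1,a,b)$, and the graph is connected.
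\end{proof}

\appendix

\section{The inequality of Kaluba, Kielak and Nowak}\label{app}

We record the form of the result of \cite{KKN} that is used in Proposition~\ref{prop:poincare}. Let $x_1,\ldots,x_m$ be a basis of $F_m$. The group $\SAut(F_m)$ is generated by the transvections $x_i\mapsto x_ix_j^{\pm1}$ and $x_i\mapsto x_j^{\pm1}x_i$, each of which fixes the other basis elements. For a two-element subset $e$ of $[m]$, let $S_e$ be the set of the eight transvections with $\{i,j\}=e$. In the real group ring of $\SAut(F_m)$, put $\Delta_e=\sum_{s\in S_e}(1-s)$ and
\[
\Delta_m=\sum_e\Delta_e,\qquad
\Adj_m=\sum_{|e\cap e'|=1}\Delta_e\Delta_{e'},\qquad
\Op_m=\sum_{e\cap e'=\varnothing}\Delta_e\Delta_{e'} .
\]
The last two sums run over ordered pairs $(e,e')$.

\begin{theorem}[{\cite[Proposition 5.7]{KKN}}]\label{thm:KKN}
The element $\Adj_5+2\,\Op_5-0.138\,\Delta_5$ is a finite sum of elements $\xi^*\xi$ in the real group ring of $\SAut(F_5)$.
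\end{theorem}

The following consequence is contained in the proof of ``Method I'' in \cite{KKN}. We include the short derivation.

\begin{prop}\label{prop:KKN}
Let $m\geq7$. In every unitary representation of $\SAut(F_m)$,
\[
\sum_{e\neq e'}\Delta_e\Delta_{e'}\geq0.046\,(m-2)\,\Delta_m .
\]
\end{prop}

\begin{proof}
Each five-element subset of $[m]$ gives a copy of $\SAut(F_5)$ in $\SAut(F_m)$. We add the inequalities of Theorem~\ref{thm:KKN} over all these subsets. Given sets of two, three and four indices lie in $\binom{m-2}3$, $\binom{m-3}2$ and $m-4$ of the subsets, respectively. After dividing by $\binom{m-3}2$, we obtain
\[
\Adj_m+\frac4{m-3}\,\Op_m\geq0.138\cdot\frac{m-2}3\,\Delta_m .
\]
If $e$ and $e'$ are disjoint, then $\Delta_e$ and $\Delta_{e'}$ are commuting positive semidefinite operators. Hence $\Op_m\geq0$. Since $4/(m-3)\leq1$, the left-hand side is at most $\Adj_m+\Op_m=\sum_{e\neq e'}\Delta_e\Delta_{e'}$.
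\end{proof}

\end{document}
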